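# Which numbers are reliability roots, and which are chromatic roots?

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the set of zeros of all-terminal reliability polynomials exactly. A number $q\neq1$ is such a zero if and only if $1/q$ is an algebraic integer and every real conjugate of $q$ lies in $[-1,0)$. In particular, reliability roots are unbounded and dense in the complex plane. This already holds for simple graphs of treewidth at most three, whereas Wagner's theorem confines the roots to the unit disc for treewidth two. We also determine the roots of simple graphs, of series-parallel networks and of $h$-polynomials of matroids. The same method determines the set of chromatic roots, and so proves the $\alpha+n$ and $n\alpha$ conjectures.

## 1. Introduction

Graphs are finite and loopless. They may have parallel edges unless they are called simple. The *conjugates* of an algebraic number are the complex roots of its minimal polynomial, including the number itself.

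### Reliability roots

The *reliability polynomial* $R_G(q)$ of a connected graph $G$ is the probability that $G$ stays connected when each edge is deleted independently with probability $q$. Its zeros are called *reliability roots*. The main previous results are these.

- Brown and Colbourn [BC] proved that all real reliability roots lie in $[-1,0)\cup\{1\}$, and that the complex roots are dense in the unit disc. They conjectured that every root satisfies $|q|\le1$.
- Wagner [W, Theorem 0.2] proved this conjecture for graphs whose blocks are series-parallel, that is, for graphs of treewidth at most two.
- Royle and Sokal [RS] disproved the conjecture in general. The largest known modulus, about $1.113$, is due to Brown and Mol [BM].
- Bencs, Piombi and Regts [BPR] found roots outside the disc in essentially every direction. They also showed that the roots are either bounded or dense in $\mathbb C$.
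- Brown and DeGagné [BD] showed that $-1$ is not a root of any simple graph. Buys [Bu] proved that the roots of simple graphs are dense in the unit disc. He and Omar [O] independently proved that their real roots are dense in $[-1,0]$.

Whether reliability roots are bounded has remained open [BPR, Bu]. Buys also asked whether the roots of simple graphs and of all graphs have the same closure. We answer both questions by determining the sets of roots themselves.

Call $q\in\mathbb C\setminus\{0\}$ **admissible** if $1/q$ is an algebraic integer and every real conjugate of $q$ lies in $[-1,0)$.

**Theorem 1.** *Let $q\in\mathbb C\setminus\{1\}$.*

1. *$q$ is a reliability root if and only if it is admissible. In that case it is a root of a graph of treewidth at most three.*
2. *$q$ is a reliability root of a simple graph if and only if it is admissible and $q\ne-1$. If $q$ is admissible and has no real conjugate, the graph can be taken to be simple and of treewidth at most three.*
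3. *$q$ is a reliability root of a graph of treewidth at most two if and only if it is admissible and all its conjugates lie in the closed unit disc.*

Part 3 is a converse to Wagner's theorem.

**Corollary 2.**

1. *The reliability roots of simple graphs of treewidth at most three are dense in $\mathbb C$.*
2. *A polynomial $P\in\mathbb Z[q]$ divides some $R_G$ in $\mathbb Z[q]$ if and only if $P(0)=\pm1$ and all real zeros of $P$ lie in $[-1,0)\cup\{1\}$.*
3. *The zeros of $h$-polynomials of matroids are exactly the admissible numbers.*
4. *For every non-real algebraic $q$, it is #P-hard to approximate $|R_G(q)|$ within a factor $e^{1/4}$, or $\arg R_G(q)$ within $1/4$.*

For example, $q^4+Nq^2+1$ divides a reliability polynomial for every integer $N\ge0$. For large $N$ it has zeros close to $\pm i\sqrt N$. Part 4 extends [BPR], where hardness is proved for algebraic points of the open unit disc outside $[0,1)$, and is reduced in general to the existence of a suitable gadget.

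### Chromatic roots

A *chromatic root* is a zero of the chromatic polynomial $P_G(x)$ of some graph. Chromatic roots are algebraic integers, and none lies in

$$J=(-\infty,0)\cup(0,1)\cup(1,32/27].$$

The first two intervals are classical and the third is due to Jackson [J]. Chromatic roots are dense in $[32/27,\infty)$ by Thomassen [T], and dense in $\mathbb C$ by Sokal [So].

Which algebraic integers are chromatic roots? This was the subject of a 2008 Newton Institute seminar, reported by Cameron and Morgan [CM], which produced two conjectures.

- The *$\alpha+n$ conjecture*: for every algebraic integer $\alpha$ there is a natural number $n$ such that $\alpha+n$ is a chromatic root.
- The *$n\alpha$ conjecture*: every positive integer multiple of a chromatic root is a chromatic root.

The first was proved for $\alpha$ of degree two in [CM] and of degree three by Bohn [Bo]. Bohn also proved the second for a dense set of chromatic roots.

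**Theorem 3.** *A complex number is a chromatic root if and only if it is an algebraic integer with no conjugate in $J$.*

Both conjectures follow. For large $n$, all real conjugates of $\alpha+n$ exceed $32/27$, and the set $\mathbb C\setminus J$ is closed under multiplication by positive integers.

### Method and credit

Suppose that a candidate number is not a root. Then every two-terminal graph has a well-defined effective weight in a number field. We show that certain additive semigroups of these weights are groups. Integrality then lets us construct exactly the weight that forces a root.

The analytic input is the existence, at each conjugate separately, of one effective weight of modulus greater than one. Lemma 5 combines the conjugates. For reliability outside the unit disc, the required weight comes from the new construction in Lemma 7.

The series and parallel rules are standard; see [So, BM, BPR]. The use of theta graphs and of joins with cliques comes from Sokal [So]. The iteration that detects $32/27$ goes back to Jackson and Thomassen. The asymptotics of complete graphs in Lemma 8 are due to Gilbert [G] and Buys [Bu]; see also [O]. The strategy of forcing algebraic structure on a set of effective weights resembles Salez's proof that every totally real algebraic integer is an eigenvalue of a tree [Sa].

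## 2. Two lemmas on number fields

Let $L$ be a number field. A *functional* is a $\mathbb Q$-linear map $\varphi:L\to\mathbb R$. Every functional has a unique expression

$$\varphi=\sum_\sigma c_\sigma\,\sigma,\qquad c_{\bar\sigma}=\overline{c_\sigma},$$

where $\sigma$ ranges over the embeddings $L\to\mathbb C$. Its *support* is $\{\sigma:c_\sigma\neq0\}$.

Call a set $\Lambda\subseteq L$ **balanced** if no nonzero functional is nonnegative on $\Lambda$.

**Lemma 4.** *If $\Lambda$ is balanced, then every nonzero element of $L$ has a positive integer multiple that is a sum of elements of $\Lambda$. The additive semigroup generated by $\Lambda$ is a group.*

*Proof.* A proper convex cone in a finite-dimensional real vector space lies in a closed half-space. Hence $\Lambda$ generates $L\otimes\mathbb R$ as a convex cone. By Carathéodory's theorem, each nonzero $c\in L$ is a positive combination of linearly independent elements of $\Lambda$. The coefficients are the unique solution of a rational linear system, so they are rational. Clearing denominators gives the first claim.

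If $a\neq0$ is in the semigroup, then $-Na$ is in it for some $N\ge1$. So is $-a=-Na+(N-1)a$. ∎

**Lemma 5.** *Let $\mathcal Y\subseteq L$ contain $1$, be closed under multiplication, and span $L$ over $\mathbb Q$. Suppose that for each embedding $\sigma$:*

- *(a) some $Y\in\mathcal Y$ has $|\sigma Y|>1$;*
- *(b) some $Y\in\mathcal Y$ has $\sigma Y\notin[0,\infty)$.*

*Then $\{Y-1:Y\in\mathcal Y\}$ is balanced.*

*Proof.* Otherwise some nonzero functional is bounded below on $\mathcal Y$. Among all nonzero functionals bounded below on $\mathcal Y$, choose $\varphi=\sum c_\sigma\sigma$ with minimal support $D$.

Let $U$ be any element of $\mathcal Y$ with $r=\max_{\sigma\in D}|\sigma U|>1$. Such elements exist by (a). Let $D'\subseteq D$ be the set where the maximum is attained. It is closed under complex conjugation. By compactness of the torus, there are integers $n_j\to\infty$ with $(\sigma U/r)^{n_j}\to1$ for all $\sigma\in D'$. For every $Y\in\mathcal Y$,

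$$\sum_{\sigma\in D'}c_\sigma\,\sigma Y=\lim_{j\to\infty}r^{-n_j}\varphi(U^{n_j}Y)\ge0,$$

because $\varphi$ is bounded below on $\mathcal Y$. Minimality gives $D'=D$. Thus $\varphi\ge0$ on $\mathcal Y$, and $|\sigma U|$ is constant on $D$.

If $Y\in\mathcal Y$ is nonzero, the same conclusion applies to $U^NY$ for large $N$. Hence $|\sigma Y|$ is also constant on $D$.

Let $T$ be the closure of the set of points

$$\bigl(\sigma Y/|\sigma Y|\bigr)_{\sigma\in D},\qquad Y\in\mathcal Y\setminus\{0\}.$$

It is a closed subsemigroup of a compact torus, so it is a compact group. The continuous function $f(\omega)=\sum_{\sigma\in D}c_\sigma\omega_\sigma$ is nonnegative on $T$. By (b), each coordinate $\omega_\sigma$ is a nontrivial character of $T$. So $f$ has Haar integral zero, and therefore vanishes on $T$.

It follows that $\varphi$ vanishes on $\mathcal Y$. Since $\mathcal Y$ spans $L$, we get $\varphi=0$, a contradiction. ∎

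## 3. Theta graphs

A *two-terminal graph* is a graph $G$ with two distinct marked vertices $s,t$. We write $G+st$ for the graph obtained by adding a new edge between them. *Parallel composition* of two such graphs identifies their corresponding terminals. *Series composition* identifies the second terminal of one with the first terminal of the other, and keeps the remaining two as terminals.

For $X\subseteq E(G)$, let $k_0(X)$ be the number of components of $(V(G),X)$ that contain neither terminal. Put

$$A_G(x,v)=\sum_{X}v^{|X|}x^{k_0(X)},\qquad B_G(x,v)=\sum_{X\text{ not joining }s\text{ to }t}v^{|X|}x^{k_0(X)}.$$

Both polynomials are multiplicative under parallel composition. A *theta graph* is a parallel composition of paths.

**Lemma 6.** *Let $x,v\in\mathbb C\setminus\{0\}$, and suppose that $\xi=1+x/v$ is non-real with $|\xi|>1$. Then there are theta graphs $\Theta$ with $B_\Theta(x,v)\ne0$ and $|A_\Theta(x,v)/B_\Theta(x,v)|$ arbitrarily large.*

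*Proof.* For a path with $\ell$ edges,

$$B=\sum_{j\ge1}\binom \ell jv^{\ell-j}x^{j-1}=\frac{v^\ell(\xi^\ell-1)}x\neq0,\qquad A=B+v^\ell.$$

Hence $A/B=1+x/(\xi^\ell-1)$.

The subsequential limits of $(\xi/|\xi|)^{-\ell}$ form a closed subgroup of the unit circle that is not contained in $\{\pm1\}$. Such a subgroup meets every open half-circle, so it contains some $\omega$ with $\operatorname{Re}(x\omega)>0$. Along a subsequence, $|\xi|^\ell x/(\xi^\ell-1)\to x\omega$. Thus $\operatorname{Re}(A/B)>1$ for some $\ell$. Take many copies of this path in parallel. ∎

## 4. Reliability roots

### 4.1 Effective weights

For $q\ne0,1$ we use the variables

$$y=\frac1q,\qquad z=\frac q{1-q}=\frac1{y-1}.$$

Note that $|y|<1$ if $\operatorname{Re}z<-1/2$, and $|y|>1$ if $\operatorname{Re}z>-1/2$.

Let $F_G(z)$ be the sum of $z^{|D|}$ over the edge sets $D$ for which $G-D$ is connected. Then

$$R_G(q)=(1-q)^{|E(G)|}F_G(z).$$

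For a two-terminal graph, let $S_G(z)$ be the same sum over the sets $D$ for which $G-D$ has exactly two components, one containing $s$ and the other $t$. When the denominators are nonzero, put

$$Z_G=\frac{S_G}{F_G},\qquad Y_G=1+\frac{F_G}{S_G}.$$

A path with $k$ edges has $F=1$ and $S=kz$. In particular, a single edge has $Z=z$ and $Y=y$. Directly from the definitions,

$$\begin{aligned}
\text{series:}&\quad F=F_1F_2, && S=S_1F_2+F_1S_2;\\
\text{parallel:}&\quad F=F_1F_2+S_1F_2+F_1S_2, && S=S_1S_2.
\end{aligned}\tag{1}$$

So $Z$ adds in series, and $Y$ multiplies in parallel. Also

$$F_{G+st}=(1+z)F_G+S_G.\tag{2}$$

Replacing every edge by a path with $k$ edges changes $F_G(z)$ and $S_G(z)$ into $F_G(kz)$ and $S_G(kz)$. This is because a set counted by either polynomial contains at most one edge of each path.

Say that a connected two-terminal graph $G$ is **expanding at $z$** if $S_G(z)\neq0$ and $|Y_G(z)|>1$.

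### 4.2 Expanding graphs

**Lemma 7.** *For every non-real $z$ there is a two-terminal graph $G$, expanding at $z$, such that $G+st$ is simple and has treewidth at most three.*

*Proof.* First suppose that $\operatorname{Re}z<-1/2$, and ignore the requirement of simplicity. Put $v=1/z$, so that $y=1+v$ and $|y|<1$.

The number $1-1/v=1-z$ is non-real and has modulus greater than one. By Lemma 6 with $x=-1$, there is a theta graph $\Theta$ for which $A=A_\Theta(-1,v)$ and $B=B_\Theta(-1,v)$ satisfy $|A|>2|B|>0$.

Form $G_N$ by adding one new vertex, the apex, and joining it to each vertex of $\Theta$ by $N$ parallel edges. Keep the terminals of $\Theta$, and let $m$ be the number of edges of $G_N$.

The quantity $v^mF_{G_N}(z)$ is the sum of $v^{|X'|}$ over the connected spanning edge sets $X'$ of $G_N$. Fix $X=X'\cap E(\Theta)$. Then $X'$ is connected and spanning exactly when each component $C$ of $(V(\Theta),X)$ has at least one edge of $X'$ to the apex. Therefore

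$$v^mF_{G_N}(z)=\sum_{X\subseteq E(\Theta)}v^{|X|}\prod_C\bigl(y^{N|C|}-1\bigr),$$

where $|C|$ counts vertices.

Similarly, $v^m(F_{G_N}+S_{G_N})$ counts the spanning edge sets that become connected when $s$ and $t$ are identified. It is given by the same formula, with the components of $s$ and $t$ treated as one component.

As $N\to\infty$, every factor $y^{N|C|}-1$ tends to $-1$. Separating the sets $X$ that join $s$ to $t$ from those that do not, we get

$$v^mF_{G_N}\to-(A-B)+B,\qquad v^m(F_{G_N}+S_{G_N})\to-A.$$

Hence $v^mS_{G_N}\to-2B\ne0$ and $Y_{G_N}\to A/(2B)$. So $G_N$ is expanding at $z$ for large $N$.

Now let $z$ be any non-real number. Choose an integer $k\ge2$ with $\operatorname{Re}(kz)\ne-1/2$. If $\operatorname{Re}(kz)>-1/2$, the path with $k$ edges satisfies the lemma.

Otherwise, take a graph $G_N$ as above that is expanding at $kz$, and replace each edge by a path with $k$ edges. The resulting graph $G$ is expanding at $z$, and $G+st$ is simple. Deleting the apex from $G+st$ leaves a theta graph with pendant paths, which has treewidth at most two. So $G+st$ has treewidth at most three. ∎

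The next lemma is needed only for simple graphs. It is known [Bu, O], and we include the proof for completeness.

**Lemma 8.** *If $0<|q|<1$, there is a two-terminal graph $G$, expanding at $z=q/(1-q)$, such that $G+st$ is simple.*

*Proof.* Put $r_n=R_{K_n}(q)$ and $p_n=(1-q)^{\binom n2}S_{K_n}(z)$. Classifying spanning subgraphs by the component of $s$ gives

$$1=\sum_{j=1}^n\binom{n-1}{j-1}r_jq^{j(n-j)},\qquad p_n=\sum_{j=1}^{n-1}\binom{n-2}{j-1}r_jr_{n-j}q^{j(n-j)}.$$

We have

$$\varepsilon_n:=\sum_{0<j<n}\binom nj|q|^{j(n-j)}\le2\bigl((1+|q|^{n/2})^n-1\bigr)\to0.$$

The first identity gives $|r_n-1|\le\varepsilon_n\max_{j<n}|r_j|$. Hence $(r_n)$ is bounded and $r_n\to1$. Since $j(n-j)-(n-1)=(j-1)(n-1-j)$, the second identity gives

$$p_n/q^{n-1}=2r_{n-1}+O(\varepsilon_{n-2})\to2.$$

So $Z_{K_n}=p_n/r_n$ is nonzero for large $n$ and tends to zero. Two copies of $K_n$ in series have non-adjacent terminals and $Y=1+1/(2Z_{K_n})$, whose modulus tends to infinity. ∎

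### 4.3 From expanding graphs to exact roots

Let $\mathcal G$ be one of the following four classes of connected graphs:

- graphs of treewidth at most two;
- graphs of treewidth at most three;
- simple graphs;
- simple graphs of treewidth at most three.

A **gadget** is a connected two-terminal graph $G$ with $G+st\in\mathcal G$. Every gadget belongs to $\mathcal G$, and every path with at least two edges is a gadget.

Gadgets are closed under series and parallel composition. For the treewidth condition, recall that gluing graphs along an edge does not increase their maximum treewidth. For parallel composition, glue $G_1+st$ to $G_2+st$ along the added edges. For series composition, glue them to two sides of a triangle.

**Proposition 9.** *Let $q\ne-1$ be admissible, and let $z=q/(1-q)$. Suppose that for each conjugate $z'$ of $z$, some gadget is expanding at $z'$. Then $q$ is a reliability root of a graph in $\mathcal G$.*

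*Proof.* Suppose that $F_G(z)\ne0$ for all $G\in\mathcal G$. Let $L=\mathbb Q(z)=\mathbb Q(y)$, and put

$$\mathcal W=\{Z_G(z):G\text{ is a gadget}\}\subseteq L.$$

By (1), if $a,b\in\mathcal W$, then

$$a+b\in\mathcal W,\qquad1+a+b\ne0,\qquad a\parallel b:=\frac{ab}{1+a+b}\in\mathcal W.$$

**Step 1: the set $\{1/a:a\in\mathcal W\setminus\{0\}\}$ is balanced.** Let

$$\mathcal Y=\{1\}\cup\{1+1/a:a\in\mathcal W\setminus\{0\}\}.$$

This set is closed under multiplication, because $1+1/(a\parallel b)=(1+1/a)(1+1/b)$.

It contains $1+1/(2z)=(1+y)/2$, whose powers span $L$. Every real conjugate of $y$ is less than $-1$, so every conjugate of $(1+y)/2$ is negative or non-real. This gives condition (b) of Lemma 5. Condition (a) is our hypothesis, since $F_G$ and $S_G$ have integer coefficients. Lemma 5 now proves the claim.

**Step 2: $\mathcal W$ is an additive group.** Let $c\in L\setminus\{0\}$. By Step 1 and Lemma 4, there are an integer $N\ge1$ and nonzero $a_1,\dots,a_m\in\mathcal W$ with

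$$\frac Nc=\frac1{a_1}+\dots+\frac1{a_m}.$$

For $n\ge1$, let $w_n=(na_1)\parallel\dots\parallel(na_m)\in\mathcal W$. Under every embedding of $L$,

$$\frac n{w_n}=n\left(\prod_{i=1}^m\Bigl(1+\frac1{na_i}\Bigr)-1\right)\longrightarrow\frac Nc.$$

Thus $w_n/n\to c/N$ under every embedding. Any functional that is nonnegative on $\mathcal W$ is therefore nonnegative at $c$. Since $c$ was arbitrary, that functional is zero.

So $\mathcal W$ is balanced. It is closed under addition, so it is a group by Lemma 4.

**Step 3: $z^j\in\mathcal W$ for all $j\ge1$.** First, $z=3z-2z\in\mathcal W$. Let $j\ge2$, and assume that all smaller positive powers of $z$ are in $\mathcal W$. If $j=2k$, then $\mathcal W$ contains

$$z^k\parallel(-z^k)=-z^{2k}.$$

If $j=2k-1$ with $k\ge2$, then $\mathcal W$ contains

$$(-z^k)\parallel(z^k-z)=\frac{z^{k+1}-z^{2k}}{1-z}=z^{k+1}+\dots+z^{2k-1}.$$

In both cases $z^j\in\mathcal W$, because $\mathcal W$ is a group.

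**Step 4: integrality.** The number $1/z=y-1$ is an algebraic integer. Hence

$$1+b_1z+\dots+b_dz^d=0$$

for some integers $b_1,\dots,b_d$. By Steps 2 and 3, $1\in\mathcal W$, and so $-1-z\in\mathcal W$. Choose a gadget $G$ with $Z_G(z)=-1-z$. Then $G+st\in\mathcal G$, and (2) gives $F_{G+st}(z)=0$. This is a contradiction. ∎

### 4.4 Proof of Theorem 1

*Necessity.* The polynomial $R_G$ has integer coefficients and $R_G(0)=1$. So the reciprocal of each root is an algebraic integer, and every conjugate of a root is again a root of $R_G$. By the theorem of Brown and Colbourn on real roots, every root other than $1$ is admissible. The extra restrictions in parts 2 and 3 are the theorems of Brown and DeGagné and of Wagner quoted in Section 1.

*Sufficiency.* Two vertices joined by $k$ parallel edges have reliability polynomial $1-q^k$. So every root of unity, including $-1$, is a root of a graph of treewidth at most two. From now on let $q\neq-1$ be admissible. Its real conjugates lie in $(-1,0)$.

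For part 1, apply Proposition 9 to graphs of treewidth at most three. At a real conjugate, a single edge is expanding. At a non-real conjugate, use Lemma 7.

For part 2, apply Proposition 9 to simple graphs, using Lemma 8 at real conjugates and Lemma 7 at the others. If there are no real conjugates, only Lemma 7 is needed, so we may use the class of simple graphs of treewidth at most three.

For part 3, assume that all conjugates of $q$ lie in the closed unit disc. If they all lie in the open disc, a single edge is expanding at each of them, and Proposition 9 applies to graphs of treewidth at most two.

Otherwise some conjugate $q'$ has modulus one. Then $1/q'=\overline{q'}$ is also a conjugate, so the set of conjugates is closed under inversion. All of them therefore have modulus one. By Kronecker's theorem the algebraic integer $1/q$ is a root of unity, and this case was settled above. ∎

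### 4.5 Proof of Corollary 2

(1) The numbers $a+bi$, with $a,b\in\mathbb Z[\sqrt2]$ and $b\ne0$, are algebraic integers with no real conjugate. They are dense in $\mathbb C$, and so are their reciprocals. Apply Theorem 1(2).

(2) The conditions are necessary by $R_G(0)=1$ and [BC]. If they hold, then each irreducible factor of $P$ has constant term $\pm1$, and its roots are admissible or equal to $1$. By Theorem 1, the identity $R_{K_2}=1-q$ and Gauss's lemma, each factor divides some reliability polynomial. Gluing graphs at a vertex multiplies their reliability polynomials.

(3) A matroid $M$ of rank $d$, with $f_i$ independent sets of size $i$, has $h$-polynomial

$$H_M(q)=\sum_if_iq^i(1-q)^{d-i}.$$

For the cographic matroid of a connected graph $G$ we have $R_G=(1-q)^{|V(G)|-1}H_M$. So every admissible number occurs.

Conversely, $H_M\in\mathbb Z[q]$ and $H_M(0)=1$. Deleting loops and coloops does not change $H_M$, so assume there are none. By a theorem of Chari [Ch], as stated in [W, (6.12)–(6.14)], $y^dH_M(1/y)$ is then a nonempty sum of products of polynomials $1+y+\dots+y^r$. It is therefore positive for $y>-1$. Hence every zero of $H_M$ is admissible.

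(4) Theorems 1.1 and 1.5 of [BPR] give the stated hardness at an algebraic $q$ whenever some two-terminal graph has $S_G\ne0$ and a non-real value $Y_G$ with $|Y_G|>1$. Lemma 7 supplies an expanding graph. If its value $Y$ is real, put $m$ copies of it in parallel with one edge. The new value $yY^m$ is non-real, and has modulus greater than one for large $m$. ∎

## 5. Chromatic roots: proof of Theorem 3

Chromatic polynomials are monic, have integer coefficients and have no zero in $J$. This proves necessity.

Now let $x$ be an algebraic integer with no conjugate in $J$. If $x$ is rational, it is a nonnegative integer, and so a chromatic root of a complete graph. Assume that $x$ is irrational, and suppose that it is not a chromatic root. Let $L=\mathbb Q(x)$.

### 5.1 Effective weights

For any two-terminal graph $G$, write $A_G(x)=A_G(x,-1)$ and $B_G(x)=B_G(x,-1)$. By inclusion–exclusion, at integer arguments at least two these polynomials count proper colourings with prescribed colours on the terminals. The two colours are equal for $A_G$ and different for $B_G$.

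In particular $P_{G+st}(x)=x(x-1)B_G(x)$, so our assumption gives $B_G(x)\neq0$. In this section put

$$Y_G=\frac{A_G(x)}{B_G(x)},\qquad\mathcal Y=\{Y_G:G\text{ is a two-terminal graph}\}\subseteq L.$$

Parallel composition shows that $\mathcal Y$ is closed under multiplication. Two isolated terminals give $Y=1$, and a single edge gives $Y=0$. For $n\ge3$, the graph $K_n$ with the edge $st$ removed gives

$$Y=\frac{(x-1)\cdots(x-n+2)}{(x-2)\cdots(x-n+1)}=\frac{x-1}{x-n+1}.\tag{3}$$

### 5.2 The hypotheses of Lemma 5

The powers of $(x-1)/(x-2)\in\mathcal Y$ span $L$. Fix an embedding $\sigma$ and put $x'=\sigma x$. Then $x'$ is non-real, or it is irrational and greater than $32/27$.

Condition (b) follows from (3). Take $n=3$ if $x'$ is non-real, and $n>x'+1$ if $x'$ is real.

**Condition (a) for non-real $x'$.** Choose an integer $k\ge1$ such that $u=x'-k$ satisfies $|1-u|>1$. Let $G$ be obtained from a theta graph $\Theta$ by adding a $k$-clique joined to all vertices of $\Theta$. Colouring the clique first gives

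$$A_G(x')=(x'-1)\cdots(x'-k)\,A_\Theta(u),\qquad B_G(x')=(x'-2)\cdots(x'-k-1)\,B_\Theta(u).$$

Hence

$$\sigma Y_G=\frac{x'-1}{u-1}\cdot\frac{A_\Theta(u)}{B_\Theta(u)}.$$

By Lemma 6 at the point $(u,-1)$, we can choose $\Theta$ so that $|\sigma Y_G|>1$.

**Condition (a) for real $x'>32/27$.** Suppose that $\mathcal Y'=\sigma(\mathcal Y)$ is contained in $[-1,1]$.

Putting two copies of a graph in series replaces $(A,B)$ by

$$\bigl(A^2+(x'-1)B^2,\;2AB+(x'-2)B^2\bigr).$$

So for every $Y\in\mathcal Y'$ we have $2Y+x'-2\ne0$ and

$$g(Y):=\frac{Y^2+x'-1}{2Y+x'-2}=1+\frac{(Y-1)^2}{2Y+x'-2}\in\mathcal Y'.$$

If $Y\in\mathcal Y'\cap[0,1)$, then $g(Y)\le1$ forces $Y<1-x'/2$. On the interval $[0,1-x'/2)$, the function

$$h(Y)=-g(Y)=\frac{Y^2+x'-1}{2-x'-2Y}$$

is positive and strictly increasing.

Define $p_0=0$ and $p_{j+1}=h(p_j^2)$. We claim that $-p_j\in\mathcal Y'$ and $0<p_j<1$ for all $j\ge1$.

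For $j=1$ we have $-p_1=g(0)\in\mathcal Y'$, so $0<p_1\le1$. Also $p_1=(x'-1)/(2-x')\neq1$, since $x'$ is irrational.

Suppose the claim holds for $j$. Then $p_j^2\in\mathcal Y'\cap[0,1)$, so $-p_{j+1}\in\mathcal Y'$ and $0<p_{j+1}\le1$. If $p_{j+1}=1$, then $p_j=(-1)(-p_j)$ belongs to $\mathcal Y'\cap[0,1)$. This gives $h(p_j)>h(p_j^2)=1$, although $-h(p_j)\in\mathcal Y'$. So $p_{j+1}<1$, and the claim follows.

Since $h$ is increasing and $p_1>p_0$, the sequence $(p_j)$ increases to a limit $p\in[0,1]$. Passing to the limit in

$$p_{j+1}(2-x'-2p_j^2)=p_j^4+x'-1$$

gives $x'=(1+p)^2(1-p)$. The maximum of this expression on $[0,1]$ is $32/27$, a contradiction. So condition (a) holds.

### 5.3 Constructing the root

Let $\mathcal A$ be the additive semigroup generated by $\{Y-1:Y\in\mathcal Y\}$. By Lemmas 5 and 4 it is a group. It is closed under multiplication, since

$$(Y_1-1)(Y_2-1)=(Y_1Y_2-1)-(Y_1-1)-(Y_2-1).$$

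It contains $-1$, from a single edge, and $1/(x-2)$, from (3) with $n=3$. Thus $\mathcal A$ contains the ring $\mathbb Z[1/\beta]$, where $\beta=x-2$.

The algebraic integer $\beta$ satisfies an equation $\beta^d+b_1\beta^{d-1}+\dots+b_d=0$ with integer coefficients. Dividing by $\beta^{d-1}$ shows that $\beta\in\mathbb Z[1/\beta]$. Hence $-x\in\mathcal A$. In other words, there are two-terminal graphs $G_1,\dots,G_k$ with

$$x+\sum_{i=1}^k(Y_{G_i}-1)=0.\tag{4}$$

Take a clique on vertices $t_1,\dots,t_k$ and one further vertex $s$. For each $i$, attach a copy of $G_i$ with terminals $s$ and $t_i$. Call the resulting graph $H$.

To count the colourings of $H$, colour the clique first. Then give $s$ either the colour of some $t_i$ or a colour not used on the clique. This gives a polynomial identity whose value at $x$ is

$$P_H(x)=x(x-1)\cdots(x-k+1)\Bigl(\prod_{i=1}^kB_{G_i}(x)\Bigr)\Bigl(x-k+\sum_{i=1}^kY_{G_i}\Bigr).$$

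The last factor is zero by (4). So $x$ is a chromatic root, contrary to our assumption. This proves Theorem 3. ∎

## 6. Questions left open

The graphs in Lemma 7 are in general not planar, and we do not know whether the reliability roots of planar graphs are bounded. Our proofs also give no useful bound on the size of the smallest graph with a prescribed reliability root or chromatic root.
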